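# Matroids over a finite field can be learned with polynomially many rank queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite field 𝔽, a representation of an n-element 𝔽-representable matroid can be found with polynomially many rank queries. Moreover, polynomially many rank values distinguish any matroid from all other 𝔽-representable matroids. The proof rests on a decomposition theorem for the set of all representations of a 3-connected matroid.

## 1. Introduction

Fix 𝔽 = GF(q), of characteristic p. All representations are over 𝔽, and all constants may depend on q. Two representations are *equivalent* if they differ by a linear isomorphism and a rescaling of the vectors.

Suppose that a matroid is given by a rank oracle and is promised to be representable. How many queries are needed to find a representation?

**Previous results.** The promise is necessary, since testing representability takes exponentially many queries (Seymour [11]; see [2] for all finite fields). For q ≤ 3 representations are unique and can be constructed efficiently (see Truemper [12]). For q = 4, 5, a 3-connected matroid has boundedly many representations [8, 9]. For q ≥ 7 it can have exponentially many [9], and I know of no earlier subexponential query bound for any such q. Král' [13] computes representations when the input is already represented over some finite field and has bounded branch-width.

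Geelen and Whittle [2] showed that O(n²) rank values certify non-representability over a *prime* field, and left the non-prime case open. Rota's conjecture would give certificates of constant size. Its solution was announced in [6], but I know of no published proof. Neither statement addresses how to tell two representable matroids apart.

**New results.**

**Theorem 1.** There is a constant d and a deterministic algorithm that finds a representation of any n-element representable matroid using O(n^d) rank queries.

A *test set* for a matroid M is a family of subsets of E(M) such that every representable matroid on E(M) with the same ranks as M on this family equals M.

**Theorem 2.** There is a constant d such that every n-element matroid has a test set of size O(n^d). In particular, non-representability over any finite field has certificates of polynomial size.

A *(k,F)-decomposition* of a representable matroid M is a tree of maximum degree at most 3, with leaves labelled by the classes of a partition of E(M), such that:

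- each edge displays a separation (A, E−A) with λ(A) < k;
- the representations of M have at most F inequivalent restrictions to each class.

**Theorem 3.** There are constants k and F such that every 3-connected representable matroid has a (k,F)-decomposition.

**Theorem 4.** There is a constant k such that vertically k-connected matroids have boundedly many inequivalent representations.

For prime fields, Theorem 4 is due to Geelen and Whittle [1], whose theorem needs only 4-connectivity. That is insufficient for non-prime q ≥ 9, and k must grow with q [4]. A result like Theorem 4 belongs to the unpublished programme outlined in [6]. Nothing from that programme is assumed here.

Our exponents are large, and Theorem 1 bounds queries rather than running time.

**Method.** The key idea comes from [1]. One removes elements while keeping representations distinct, until elements with *freedom* appear. One then shows that many such elements cannot be well connected to each other. We carry this out relative to a tangle, which makes it work over every finite field. Section 6 converts Theorem 3 into test sets by a zero-sum argument and the polynomial method.

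Besides standard matroid theory [10], Ramsey's theorem and the sunflower lemma, we use three published results. Tangles are defined in §2.3.

- **(T1)** [3] A 3-connected representable matroid with a PG(2,q)-minor is uniquely representable, up to field automorphisms.
- **(T2)** [5] For all c and g, every tangle of sufficiently large order in a representable matroid dominates a square-grid minor with at least g rows. In particular, no small set of order at most c contains an entire row.
- **(T3)** [7, 14] Let 𝒜 be a family of sets of order less than θ that covers E. Then either some tangle of order θ contains 𝒜, or there is a tree as above whose edges display separations of order less than θ and whose leaf classes are subsets of members of 𝒜.

## 2. Preliminaries

### 2.1 Connectivity

We write ⟨A⟩ for the span of A and ∂A = ⟨A⟩ ∩ ⟨E−A⟩ for its *guts*. The *order* of A is λ(A) = dim ∂A. The *trace* of S ⊆ A is ⟨S⟩ ∩ ∂A. We let κ(A,B) be the least order of a set that contains A and avoids B. To *remove* an element is to delete or contract it.

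These definitions also apply to *arrangements*, whose elements are subspaces. We only ever remove elements of dimension at most 1. The following fact is used throughout.

> **(R)** If elements outside A are removed and λ(A) does not change, then A, together with its guts, is unchanged. Hence so are the orders of all subsets of A.

**Lemma 2.1** (Tutte's linking theorem, for nested sets). Let A ⊆ B, let T be disjoint from B, and let v ∉ B ∪ T. Then deleting or contracting v preserves both κ(A,T) and κ(B,T). Deletion does so if v ∈ ⟨T⟩.

*Proof.* Suppose that X witnesses a drop for A₁ ∈ {A,B} after deletion, and Y witnesses a drop for A₂ ∈ {A,B} after contraction. Submodularity of rank gives

λ(X∩Y) + λ(X∪Y∪v) ≤ λ_{∖v}(X) + λ_{/v}(Y) + 1 < κ(A₁,T) + κ(A₂,T).

This is impossible, since A₁ and A₂ are nested. If v ∈ ⟨T⟩, then deleting v does not change the order of any set avoiding T ∪ v. ∎

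To *link away* a set is to remove its elements by this lemma, never contracting an element of ⟨T⟩.

### 2.2 Parts and weights

The *A-part* of a representation consists of the vectors of A together with the subspace ∂A, up to isomorphism and rescaling. Equivalently, it consists of the projection of the row space to 𝔽^A and the intersection of the row space with 𝔽^A, up to rescaling. The notion is therefore self-dual.

For a family X of representations, the *weight* w(A) is the number of distinct A-parts occurring in X. Singletons have weight 1.

**Lemma 2.2.** There is an increasing function c(k) with the following properties.

(a) The A-part determines the B-part for every B ⊆ A, also after removing elements of A.

(b) If λ(A) ≤ k, then removing elements outside A multiplies w(A) by at most c(k).

(c) If λ(A), λ(B) ≤ k, then w(A∪B) ≤ c(k)w(A)w(B).

(d) If λ(A) ≤ 1, then the A-part and the (E−A)-part determine the representation.

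(e) If λ(A) ≤ k, then the representations can be divided into at most c(k) *types* as follows. Whenever x and y have the same type, some representation has the A-part of y and the (E−A)-part of x.

*Proof.* For (a), note that ∂B = ⟨B⟩ ∩ (⟨A−B⟩ + ∂A), and that the effect of a removal inside A can be computed within ⟨A⟩. In (b), the new part is (⟨A⟩/U₁, U₂/U₁) for subspaces U₁ ⊆ U₂ ⊆ ∂A.

For (c), replace B by B−A, which has order at most 2k. The (A∪B)-part is determined by the two parts and two subspaces of ∂A ⊕ ∂B: the kernel of the addition map, and the preimage of ∂(A∪B). Part (d) is the uniqueness of direct sums and 2-sums.

Part (e) is a cut-and-paste argument in the spirit of [15]. For S, S′ ⊆ A, write S ≈ S′ if dim(⟨S⟩∩⟨T⟩) = dim(⟨S′⟩∩⟨T⟩) for all T ⊆ E−A. This relation depends only on the matroid. It has boundedly many classes, because sets with equal traces are related.

In each representation identify ∂A with 𝔽^{λ(A)}. Let its type be the set of all pairs (class of S, trace of S). If x and y have the same type, glue y|A to x|(E−A) along the guts. The trace in y of any S is the trace in x of some S′ ≈ S. Hence every set S ∪ T has the correct rank. ∎

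### 2.3 Tangles

A *tangle of order θ* declares one side of each separation of order less than θ to be *small*, so that no three small sets cover E and no set E−e is small. Subsets of small sets, and unions of two small sets, are small whenever their order is less than θ.

Let ρ(A) be the least order of a small superset of A, or θ if there is none. This is a matroid rank function [7]. A small set K is *closed* if every small proper superset has larger order. The *closure* of A is its largest small superset of order ρ(A). The symbols cl and cl* keep their usual meaning in M.

Submodularity and (R) give two facts.

> **(O)** If K is closed and Q ⊄ K is small, then λ(Q∩K) < λ(Q).
>
> **(P)** If K is small and λ(K) = ρ(K), then λ(Q∩K) ≤ λ(Q) for every small Q. So removals outside K that preserve ρ(K) also preserve ρ on all subsets of K.

For a fixed set W, the function κ(·,W) is also a matroid rank function, and (P) holds for it in the same way.

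### 2.4 Marks and units

A *mark* is a non-coloop z together with representations x and y that coincide on E−z, such that L = ⟨x_z, y_z⟩ has dimension 2. Thus z is not fixed, in the terminology of [1]. A *comark* is a mark of M*.

Let λ_L be the order function of the arrangement in which z is replaced by L. Since L ⊆ ⟨E−z⟩, for every Q containing z we have

λ_L(Q) = λ(Q) if L ⊆ ⟨Q⟩, and λ_L(Q) = λ(Q) + 1 otherwise.

The mark is *live* if λ_L(Q) ≥ 2 for every small Q containing z. It is *anchored* in K if z ∈ K and L ⊆ ⟨K⟩. For an anchored mark, (P) also applies to λ_L, so the removals described there keep it live.

A *unit* is a small set U with λ(U) = ρ(U) = 2. Two representations are *alike* on U if some isomorphism between their guts ∂U matches the traces of every S ⊆ U. This is an equivalence relation, and it depends only on the U-parts.

**Lemma 2.3.** Suppose that x and y are alike on a unit U, and have the same Q-part for every Q ⊆ U with λ(Q) ≤ 1. Then they have the same U-part.

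*Proof.* Attach a copy of PG(2,q) to x|U and to y|U along ∂U, compatibly with the given isomorphism. As the traces match, we obtain two representations of one matroid.

Repeatedly replace a subset of U of order at most 1 by a basis of its guts. Then delete the elements parallel to points of the plane. The result is 3-connected. Indeed, one side of a separation of order at most 1 contains at most one point of the plane, and moving that point across does not increase the order.

By (T1), the two resulting representations are semilinearly equivalent. They agree on the plane, so the equivalence is linear. Restore the replaced sets using Lemma 2.2(d). ∎

## 3. Wheels

**Lemma 3.1.** There is a constant N₀ such that every matroid with a spanning wheel restriction W has at most N₀ inequivalent representations.

*Proof.* Binary matroids are uniquely representable. So we may normalise the spokes to be a basis s₁,…,s_t and the rim to be r_i = s_i − s_{i+1}, with indices modulo t.

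Let σ_i be the sum of the first i coordinates, for 0 ≤ i ≤ t. Then σ₁,…,σ_t is dual to the basis h₁ = r₁, …, h_{t−1} = r_{t−1}, h_t = s_t, and s_i = h_i + … + h_t.

The kernel of each σ_i − σ_j is spanned by elements of W. So the matroid determines which of the values σ_i(e) are equal, and each element e has at most q! possible positions.

Suppose there are very many representations. Choose an element whose position varies, keep its most popular position, and repeat. This yields a representation x, a long sequence e₁, e₂, …, and representations x_j that agree with x on e₁,…,e_{j−1} but not on e_j.

Work in x, and let L_j be the span of the two positions of e_j. Since x_j represents the same matroid:

> (∗) A subset of W ∪ {e₁,…,e_{j−1}} that spans e_j also spans L_j.

In particular, a pair (σ_a, σ_b) is injective on at most q+1 of the L_j. Otherwise two of the corresponding e_j would be parallel modulo its kernel. We now pass to subsequences freely and contradict (∗).

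**Case 1: some σ_a is nonzero on very many L_j.** We may assume that either a = t, or σ_t vanishes on all these L_j. By (∗), we can scale so that σ_a(e_j) = 1.

Let p_j span L_j ∩ ker σ_a, and choose b_j with σ_{b_j}(p_j) ≠ 0. Each σ_b is nonzero on at most q+1 of the p_j. So we may assume that σ_{b_l}(p_j) = 0 for l ≠ j, and that all the b_j lie on one side of a.

By Ramsey's theorem, we may assume that σ_{b_l}(e_j) equals u, d or v according as l < j, l = j or l > j. Keep exactly m = p(q−1) terms, and put f_j = h_{b_j}.

Factor out all h_i with i < t other than h_a and the f_j. If a < t, also factor out s_t when the b_j exceed a, and s_a when they do not. The quotient has basis h_a, f₁,…,f_m, and in it L_j = ⟨e_j, f_j⟩. The vector f = f₁ + … + f_m spans the image of an element of W: in the three cases this is r_t, s_{a+1} or s₁.

- If d = v, then {e_{m−1}, f₁,…,f_{m−1}} spans e_m but not f_m.
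- If d = u, then {h_a, f} spans e_m but not f_m.

Otherwise put γ = (d−v)/(d−u). The f_l- and f_{l+1}-coordinates of Σ c_j e_j are equal exactly when c_{l+1} = γc_l. Also 1 + γ + … + γ^{m−1} = 0. Hence {f, e₁,…,e_{m−1}} spans e_m.

If this set spanned f_m, the coefficients would satisfy c_j = γ^{j−1}c₁ for j < m and would sum to 0. That forces c₁ = 0, which is absurd. Each possibility contradicts (∗).

**Case 2: each σ_a is nonzero on boundedly many L_j.** We may assume that σ_t vanishes on every L_j. We may also assume that there are a_j < b_j < t such that (σ_{a_j}, σ_{b_j}) is injective on L_j and vanishes on the other lines.

By (∗), both of these coordinates of e_j are nonzero. We may assume that they are (1,g), with the same g for all j.

Suppose that the intervals [a_i,b_i] and [a_j,b_j] overlap, where i < j. Factor out all h_l except the four indexed by their ends. Two spokes then span ⟨h_{a_i}+h_{a_j}, h_{b_i}+h_{b_j}⟩. Together with e_i they span e_j but not h_{a_j}, contradicting (∗).

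So the intervals are disjoint. Keep 2(q−1) of them, and factor out all rim elements except those indexed by their ends. In the resulting wheel, factor out the spoke inside each interval. In cyclic order, the lines become ⟨u_l, u_{l+1}⟩ for a basis (u_l), and the chosen elements become u_l − g u_{l+1}.

Since g^{q−1} = 1, we have Σ g^l(u_l − g u_{l+1}) = 0. So each chosen element is spanned by the others. The functional u_l ↦ g^{−l} vanishes on all of them, but on none of the lines. This contradicts (∗). ∎

**Lemma 3.2.** For every t there is θ such that the following holds. Let M be representable with a tangle of order θ. Let K be small with λ(K) = ρ(K) ≤ t, and let at most t live marks in K be given.

Then, by removing elements outside K, we can obtain a minor with a wheel restriction W, disjoint from K, such that κ(K,W) = λ_M(K), and for each given mark λ_L(Q) ≥ 2 whenever z ∈ Q and Q avoids W.

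*Proof.* Call (K, λ, λ_M(K)) and the triples ({z}, λ_L, 2) the *demands* (A_i, λ_i, k_i). Then Σ k_i ≤ 3t. Let c be large in terms of t, and let G = M/C∖D be a much larger grid, given by (T2).

A separation of G of order at most c splits at most 4c square faces. This is because the faces fall into four classes of vertex-disjoint circuits. The rows and columns of faces containing no split face all lie on the same side. So the other side has at most 64c² edges.

Call a set of order at most c *thin* if it contains at most 64c² grid edges. In M, the thin sets are exactly the small sets of order at most c.

*Step 1: approach the grid.* Contract elements of C−K and delete elements of D−K, one at a time, as long as every thin Q ⊇ A_i keeps λ_i(Q) ≥ k_i for every i. Let M′ be the result.

Each remaining element of C ∪ D lies in a thin set Q ⊇ A_i with λ_i(Q) = k_i, for some i. For fixed i, these sets are closed under union, by submodularity. Their union J over all i therefore has order at most 3t and contains boundedly many grid edges.

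Put R = E(M′) − J. In a representation of M′, the vectors of R represent G|R modulo a subspace T of dimension at most 3t. After rescaling, the signed sum around any cycle in R lies in T.

*Step 2: construct many wheels.* Put n = 3t+3. Take very many disjoint blocks of (n+2)q^{6t} consecutive columns that are not incident with J.

For each column of a block, record two vectors of T. They are the sums around the two rectangles between the block's first column and this column, one using rows 1 and 2, and one using rows 2 and 3. Some columns j₀ < … < j_{n+1} have the same record.

Take the following subgraph:

- the rectangle on rows 1 and 3 between columns j₀ and j_{n+1};
- the path in row 2 from column j₁ to column j_n;
- the edges joining rows 2 and 3 in columns j₁,…,j_n.

All its cycles sum to zero, so M′ restricted to it is its cycle matroid. Contracting a forest turns it into a wheel with n spokes. Thus block s supplies a forest C_s of bounded size and a wheel restriction W_s of M′/C_s.

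*Step 3: one of these wheels works.* Suppose not. Then for one demand i and very many s, there is a set X_s ⊇ A_i that avoids W_s ∪ C_s and has λ_i(X_s) < k_i in M′/C_s. Its order in M′ is at most c.

The set X_s is thin. Otherwise it contains a whole row below row 3. Contracting vertical paths makes that row span n−1 independent rim elements of W_s, contradicting the bound on its order.

By the sunflower lemma, we may assume that the bounded sets (X_s ∩ R) ∪ C_s have a common pairwise intersection Y. Put U = J ∪ Y. It has bounded order and boundedly many grid edges.

After discarding boundedly many indices, the C_s avoid U. Their spans form a direct sum. In the arrangement of demand i, this sum meets ⟨U⟩ in a space of bounded dimension. Discarding an index that occurs in a nonzero vector of the intersection lowers its dimension. So we may assume that the intersection is zero.

Contract all the remaining C_s. Every Q with A_i ⊆ Q ⊆ U still has λ_i(Q) ≥ k_i, while λ_i(X_s) < k_i. Distinct X_s intersect only inside U. By submodularity, each further X_s lowers the order of their union by at least 1. That order eventually becomes negative, a contradiction. ∎

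## 4. A large tangle has few marks and units

**Lemma 4.1.** Consider an arrangement consisting of subspaces Γ, Δ, L and a set P of vectors. Suppose that

dim Δ = κ(Δ,Γ) = a, dim L = κ(L,Γ) = 2, and κ({Δ,L},Γ) > a.

Then we can contract a subset of P so that Γ, Δ and L keep their dimensions, P lies in Γ+L, and one of the following holds:

(i) Δ, L ⊆ Γ;

(ii) Δ ∩ L = 0, and Γ+Δ = Γ+L has dimension dim Γ + 1.

*Proof.* We remove all of P while preserving the hypotheses and dim Γ.

If some nonempty Q ⊆ P has λ(Q ∪ {L}) = 2, link Q away, keeping L linked to everything outside Q ∪ {L}. By (R), the hypotheses persist.

Otherwise remove any element by Lemma 2.1, applied to {Δ} ⊆ {Δ,L}. Sets containing L but not Δ still have order at least 2, because no such Q existed. Sets containing both have order greater than a. This suffices if a ≥ 1, and Δ is irrelevant if a = 0.

At the end, Δ ⊆ Γ+L and L ⊆ Γ+Δ. With δ = dim(Γ+L) − dim Γ, the third hypothesis reads dim(Δ+L) − δ > a. This gives (i) or (ii).

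Finally, restore the deleted vectors, and contract a maximal subset of them that is independent modulo Γ+L. ∎

**Proposition 4.2.** There is a constant n₀ such that for every t there is θ with the following property. In a representable matroid with a tangle of order θ, no small set K with λ(K) = ρ(K) ≤ t contains either of the following.

(A) n₀ live marks forming a ρ-independent set.

(B) Sets K₀ ⊂ … ⊂ K_{n₀} with λ(K_j) = ρ(K_j), and units U_j ⊆ K_j − K_{j−1} with ρ(K_{j−1} ∪ U_j) > ρ(K_{j−1}), such that for each j some representations x_j, y_j are alike on U₁,…,U_{j−1} but not on U_j.

*Proof.* Put m = N₀² + 1 and n₀ = max(3m, 2^m). Apply Lemma 3.2. From now on, "small" is replaced by "avoiding W", and ρ by κ(·,W). By (P), the hypotheses persist. Normalise all representations on W, and put Γ = ⟨W⟩.

**Descending a chain.** Let K₀ ⊂ … ⊂ K_m satisfy λ(K_j) = κ(K_j,W). A minor is at *stage j* if:

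- it is obtained by contracting elements outside K_j;
- W is still a wheel restriction, and λ(K_j) is unchanged;
- every element outside K_j lies in Γ.

Stage m is reached by making the contractions given by Lemma 2.1, and then contracting further elements that are independent modulo Γ.

We pass from stage j to stage j−1 using Lemma 4.1. Here Δ = ∂K_{j−1}, the line L replaces a mark or a unit, and P is the rest of K_j − K_{j−1}. After stage 0, we contract a basis of K₀ modulo Γ, so that W becomes spanning.

The *record* of a representation at stage j consists of the positions of the elements outside K_j, the subspace ⟨K_j⟩ ∩ Γ, and its records at the preceding stages. The final representation determines all the records. By Lemma 3.1, there are at most N₀ different records at stage 0.

**Excluding (B).** One of x_i, y_i fails to be alike on U_i with at least half of the later pairs. By repeated halving, we obtain a chain of length m and representations u₁,…,u_m such that u_i and u_j are not alike on U_i whenever i < j.

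We claim that if x and y are not alike on U = U_j, then stage j−1 can be chosen to give them different records.

Apply Lemma 4.1 with L = ∂U. Its conclusions are statements about ranks, so they hold in every representation. Contracting a basis of U modulo L projects U onto L. For any S ⊆ U with a one-dimensional trace π, we can make some element land on π. To do so, take a minimal subset of S with nonzero trace, and put all but one of its elements into the basis.

In case (i), this reaches stage j−1. If the records agree for every choice, then all one-dimensional traces agree. These traces span L, so x and y are alike.

In case (ii), put h = L ∩ Γ. For π ≠ h, also contract the element on π. This reaches stage j−1, and the record determines both h and (Δ+π) ∩ Γ. There is a natural isomorphism

L → ((Δ+L) ∩ Γ)/(Δ ∩ Γ),

which sends π to the image of (Δ+π) ∩ Γ, and h to the image of h.

Suppose that the records agree for every choice. If there are two distinct traces π ≠ h, their records determine the quotient space above. The two natural isomorphisms then show that x and y are alike. Otherwise both representations have just two one-dimensional traces, which correspond, and again they are alike. This proves the claim.

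Now descend. Suppose that u_{j+1},…,u_m have distinct records at stage j. Then u_j shares its record with at most one of them, and the claim lets us separate those two. We obtain m > N₀ distinct records, a contradiction.

**Anchored chains.** Call K₀ ⊂ … ⊂ K_i an *anchored chain* if λ(K_j) = κ(K_j,W) for all j, and each K_j with j ≥ 1 anchors a live mark z_j with κ(K_{j−1} ∪ z_j, W) > λ(K_{j−1}).

There is no anchored chain of length m. To see this, descend using the line L of z_j and its pair x, y. We have z_j ∉ cl*(K_{j−1}), so replacing z_j by L does not change Δ.

In case (i), the two positions of z_j give different records. In case (ii), neither position lies in Γ, since both would lie there if one did. Contract z_j. The records then contain (Δ+⟨x_{z_j}⟩) ∩ Γ and (Δ+⟨y_{z_j}⟩) ∩ Γ. These subspaces have dimension a. If they were equal, they would equal Δ, which is not contained in Γ.

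So the pair of z_j has different records at stage j−1. For i < j, the pair of z_i has equal records at that stage, because z_i is anchored in K_i. The m marks therefore give m > N₀² distinct pairs of records, a contradiction.

**Excluding (A).** Consider minors, with W as a restriction, that have an anchored chain of length i and a set Z of 3m−2i live marks satisfying

κ(K_i ∪ Z, W) = λ(K_i) + |Z|.

By (A), such a minor exists with i = 0 and K₀ = ∅. Choose i maximal, so that i < m, and then choose the minor minimal.

If E = W ∪ K_i ∪ Z, the displayed equation gives Z ⊆ cl(W). Each mark then gives two representations of the restriction to W ∪ Z that differ exactly at that mark. Since |Z| > N₀², this contradicts Lemma 3.1.

So there is another element v. Remove it by Lemma 2.1, applied to K_i ⊆ K_i ∪ Z. The chain survives by (P). By minimality, some z ∈ Z ceases to be live. Hence, before the removal, there is a set Q that avoids W, contains z and v, and has λ_L(Q) = 2.

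Suppose λ(Q) = 2, so that L ⊆ ⟨Q⟩. Let K_{i+1} be a set of least order that contains K_i ∪ Q and avoids W. Its order is at most λ(K_i) + 2, so at least |Z|−2 marks remain independent over it. This contradicts the maximality of i.

Therefore λ(Q) = 1. Submodularity gives λ(Q ∩ K_i) = 0, so we may assume that Q avoids K_i. By independence, no other mark of Z lies in cl*(Q). So the lines of all the other marks lie in ⟨E−Q⟩.

Link away Q−z, keeping L linked to E−Q. This preserves λ_L(E−Q) = 2 and λ(E−Q) = 1. By (R), all our conditions survive, contradicting minimality. ∎

## 5. The structure of the set of representations

**Lemma 5.1.** Let K ⊊ Z, and suppose that λ(Q) > λ(K) whenever K ⊊ Q ⊆ Z. Then some element of Z−K can be removed while preserving both λ(K) and this property.

*Proof.* Put a = λ(K). By Tutte's linking theorem, Z−K has a partition (C,D), with C independent and D coindependent, such that K has order a in M/C∖D.

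For Y ⊆ Z−K, put M_Y = M/(C−Y)∖(D−Y). Call Y *good* if every Q with K ⊊ Q ⊆ K ∪ Y has order greater than a in M_Y. The empty set is good. So it suffices to extend any good Y ≠ Z−K by one element.

Suppose this is impossible, and put C′ = C−Y and D′ = D−Y. For each v ∈ C′ ∪ D′, the offending set in M_{Y∪v} must be K ∪ v. So v lies in cl(K) or cl*(K) there. Its prescribed removal does not lower λ(K). It follows that, in M,

D′ ⊆ cl(K ∪ C′) and C′ ⊆ cl*(K ∪ D′).

Put R = E − (K ∪ C′ ∪ D′). The second inclusion gives r(R ∪ C′) = r(R) + |C′|. Hence

λ(K ∪ C′ ∪ D′) = r(K ∪ C′) + r(R ∪ C′) − |C′| − r(M) = λ_{M_Y}(K) = a,

a contradiction. ∎

**Theorem 5.2.** There are constants θ and F such that every tangle of order θ in a 3-connected representable matroid has a small set A with w(E−A) ≤ F. Here the weight is taken over all representations.

*Proof.* A *(θ,F)-state* consists of a matroid M, a tangle of order θ, a closed set K, and a family X of representations, such that:

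1. w(K) = 1;
2. X is *clean*: every small set of order at most 1 that avoids K has weight 1;
3. w(E−A) > F for every small A.

A counterexample to the theorem is a state with K = ∅.

We perform 5n₀ rounds. Each round passes to a minor and enlarges K, increasing λ(K) by at most 2. It produces a new live mark or comark, anchors an old one, or produces a new unit. We show that a round can end in a (θ′,F′)-state, for any prescribed θ′ and F′, provided that θ and F are large enough.

The parameters are chosen in this order: b large in terms of θ′ and n₀; then H large in terms of b; then θ = 4b; and finally F very large.

**Reduction.** Suppose that a small set Q avoids K and satisfies λ(Q) ≤ 1 and λ(Q) < |Q|. By Lemma 2.1, shrink Q to λ(Q) elements without changing its order.

Every separation of the new matroid lifts to one of the same order. Since w(Q) = 1, the weights are also the same. So we still have a state.

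By (O), no mark or comark in K lies in cl(Q) ∪ cl*(Q). Hence (R) shows that they all remain live. Call M *reduced* if no such Q exists. We reduce at the start of each round.

**Moves and stopping rules.** A *move* removes an element v ∉ K and then replaces K by its closure. Below we specify tangles such that, if a set Q of low order is small after a move, then Q ∪ v was small before it. As K was closed, a move preserves λ(K) = ρ(K).

We stop *just before* a move if one of the following applies, tested in order.

*(S1) Two inequivalent members x, y of the working family become equivalent.*

By duality, assume that v is deleted. After normalisation, x and y make v a mark. We show that it is live.

Suppose that Q contains v, is small, and has λ_L(Q) ≤ 1. By (O), Q ∩ K is a union of components of M. So we may assume that Q avoids K. Then x and y have the same Q-part, by cleanliness. They have the same (E−Q)-part, because λ_L(Q) ≤ 1. By Lemma 2.2(d) they are equivalent, a contradiction.

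Let K′ be the closure of K ∪ v.

*(S2) An existing mark or comark z ceases to be live.*

By duality, assume that z is a mark. Some small Q containing z and v has λ_L(Q) ≤ 2. By (O) and liveness, λ(Q) > λ(Q∩K) ≥ 1. Thus λ(Q) = λ_L(Q) = 2, and L ⊆ ⟨Q⟩.

Let K′ be the closure of K ∪ Q. The mark is anchored in K′, so it never triggers this rule again.

*(S3) Cleanliness fails for X or for the working family.*

Then two members x, y of that family have different Q-parts after the move, where Q has order at most 1 and avoids the new closure of K. Put U = Q ∪ v. It avoids K and has order at most 2, and x and y have different U-parts.

By (O) and cleanliness before the move, no small superset of U has order at most 1. So U is a unit. By Lemma 2.3, x and y are not alike on U. They are alike on all earlier units, because both families below are constant on the set K with which the round began.

Let K′ be the closure of K ∪ U.

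**Phase 1: finding a set in which to work.** Unless we stop first, we will reach a reduced matroid M° with a set Z ⊇ K such that:

- **(Z1)** λ(Z) ≤ 2b and w(Z) > H.
- **(Z2)** Every minor obtained by removing elements of Z without changing λ(Z) has a tangle of order ⌊b/4⌋, which in M° agrees with the current tangle. Smallness of Q depends only on Q−Z. Every small Q satisfies λ(Q∪Z) ≥ λ(Z) and w(E−Z−Q) > F₁, where F₁ → ∞ as F → ∞.

By (R), the orders and weights of subsets of E−Z are the same in all these minors.

Suppose first that some small A of order at most b has weight greater than H. Let Z be the closure of A ∪ K. Declare Q small when Q ∪ Z is small in M. Then (Z1) and (Z2) follow directly.

Otherwise, call a separation *balanced* if both sides have weight greater than H. There is none of order at most b. As long as this remains so, do the following, with working family X:

- choose e ∉ K;
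- make the move given by Lemma 5.1 for K and the closure of K ∪ e;
- reduce.

After such a move, every separation of order less than b has a side of weight at most H₁ = c(b)H, by Lemma 2.2(a,b). Unless (S1) applies, we still have w(E) > F. By Lemma 2.2(c), these light sides form a tangle of order b, compatible with the previous one. The complement of each small set has weight at least F/(c(b)H₁).

The set K stays closed. Indeed, if a small Q ⊋ K had order at most λ(K) after the move, then Q ∪ v would lie in the closure of K ∪ e. This is excluded by Lemma 5.1.

Each move shrinks the matroid. So, unless we stop, we reach a reduced M° with a balanced separation (A,B) of order at most b. Say w(A) ≤ w(B).

Start with Z = A ∪ K. By Lemma 2.2(c), w(E−Z) tends to infinity with F. As long as some Z′ ⊇ Z has λ(Z′) < λ(Z) and w(E−Z′) ≥ √w(E−Z), replace Z by Z′. There are at most 2b replacements, so w(E−Z) still tends to infinity with F. Also λ(Z) < 3b/2, and (Z1) holds.

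To verify (Z2), let (Q,Q′) be a separation of order less than b/4 in one of the minors. Submodularity, together with λ(Q∩Z) + λ(Q′∩Z) ≥ λ(Z), gives

λ(Q−Z) + λ(Q′−Z) ≤ 2λ(Q) + λ(Z) < 2b.

So one of Q−Z and Q′−Z has order less than b, also in M°. Consequently one of them has weight at most H₁.

Declare Q small if w(Q−Z) ≤ H₁. Lemma 2.2(c) gives the tangle axioms. It also gives

w(E−Z−Q) ≥ w(E−Z)/(c(3b)H₁) ≥ √w(E−Z)

for every small Q. By the choice of Z, this implies λ(Q∪Z) ≥ λ(Z).

**Phase 2: forcing a stop.** Write K° for the present K. By Lemma 2.2(e), there is a family Y of at least H/c(2b) representations with a common (E−Z)-part and pairwise different Z-parts, each occurring in X.

The family Y is constant on K°. It is clean because M° is reduced. Make Y the working family.

We maintain a partition Z = Z′ ∪ I, starting with I = ∅, such that:

- λ(Z) never changes, and λ(Z′) = λ(Z) − |I|;
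- K° ⊆ Z′, and λ(Q) > λ(K°) whenever K° ⊊ Q ⊆ Z′.

The last condition holds initially, because subsets of Z of low order are small and K° is closed.

The closure K may grow during this phase. However, (Z2) gives λ(K ∪ Z′) ≥ λ(Z) − |I| = λ(Z′). So λ(K ∩ Z′) ≤ λ(K°), and hence K ∩ Z′ = K°.

While Z′ ≠ K°, apply the first available rule, with v ∈ Z′ − K°:

1. If λ(Z′−v) < λ(Z′), transfer v to I.
2. If v ∈ cl(E−Z′), delete v. If v ∈ cl*(E−Z′), contract v.
3. Otherwise, make the move given by Lemma 5.1 for K° and Z′.

Rule 2 does not change the order of any subset of Z′−v. Rules 2 and 3 both preserve λ(Z′), because the earlier rules were unavailable. So the conditions are maintained.

If we reached Z′ = K°, then E would be the union of K°, E−Z and at most 2b singletons. Each of these has Y-weight 1. By Lemma 2.2(c), the number of inequivalent members of Y would be bounded in terms of b. Since H is large, we must stop before this point.

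**Ending the round.** We now have K′, a clean family X, and a tangle of order at least ⌊b/4⌋. The complement of each small set has weight greater than τF′, where τ = c(10n₀).

Divide X into at most τ types with respect to K′. For at least one type, every small A of order less than θ′ satisfies w(E−K′−A) > F′. Otherwise, the union of K′ with one offending set per type would be small, and its complement would have weight at most τF′.

Keep this type, and use Lemma 2.2(e) to give all its members the same K′-part. Parts outside K′ do not change. We obtain a (θ′,F′)-state.

**Conclusion.** Choose the parameters backwards, so that the final tangle is large enough for Proposition 4.2 with t = 10n₀.

Each mark or comark triggers (S2) at most once. So 5n₀ rounds produce n₀ marks, n₀ comarks, or n₀ units. Each of these was found outside a closed set containing its predecessors. By (P), the relevant values of ρ persist to the end, and by (S2) the marks and comarks are still live.

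We therefore have (A) in M or M*, or else (B). This contradicts Proposition 4.2. ∎

*Proof of Theorem 3.* Apply (T3) to the family of sets of order less than θ and weight at most F. This family contains all singletons. By Theorem 5.2, a tangle containing it would contain two complementary sets. So the required tree exists. ∎

*Proof of Theorem 4.* Take k = θ+1, and assume that M is simple. If r(M) ≤ 3θ, then M has bounded size. Otherwise, the sets of rank less than θ form a tangle of order θ. Its small sets have bounded size, and hence bounded weight. Apply Theorem 5.2 and Lemma 2.2(c). ∎

## 6. Test sets

**Proposition 6.1.** Fix k and F. Let M be an n-element matroid such that N = M∖e is representable and has a (k,F)-decomposition. Then there is a family of n^{O(1)} sets such that every representable M′ with M′∖e = N that agrees with M on this family equals M.

*Proof.* Include E and E−e in the family. We may then assume that e is a coloop of neither matroid.

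A *near-basis* is an independent set of N of size r(N)−1. It is *wrong* for M′ if it spans e in exactly one of M and M′. An extension is determined by the hyperplanes that span the new element. So every M′ ≠ M has a wrong near-basis. We construct a short list that always contains one.

**Balancing the tree.** Recursively split the decomposition tree at an internal vertex. Use a centroid when the current subtree has at most two boundary edges. When it has three, use the median of those edges.

Each resulting subtree has at most three boundary edges, and sizes halve at least every second step. This gives a rooted tree of depth O(log n), with O(n) *nodes*, each a subset of E(N). Every non-leaf node is partitioned by at most three children. The leaves are the classes of the decomposition. Every node has order at most h = 3k+1 in both M and M′.

**Standard pieces.** A *piece* of a node Z is a set S ∩ Z, where S is a near-basis. Its rank is at least r(Z) − h. Call pieces S₁ and S₂ *equivalent* if

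r_M(S₁ ∪ T) = r_M(S₂ ∪ T) for all T ⊆ E(M) − Z.

Replacing a piece of a near-basis by an equivalent one gives a near-basis. It does not affect whether e is spanned in M.

In M′, the corresponding equivalence class of a piece is determined by its size and its trace on ∂Z. So there are at most σ classes in M′, for a constant σ. If M has more than σ classes at some node, then O(σ²) rank values exclude every M′, and we are done. Assume otherwise.

Working upwards from the leaves, choose a *standard* piece in each class, so that each standard piece is a union of standard pieces of the children. This is possible because replacing the pieces of the children by equivalent ones preserves the class.

**Zero-sum claim.** There is a constant ℓ with the following property. Let S be a near-basis, let Z₁,…,Z_ℓ be disjoint nodes, and let S′_i be equivalent to S_i = S ∩ Z_i. Then some nonempty set of the replacements S_i → S′_i does not affect whether e is spanned in M′.

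*Proof of the claim.* Work in a representation of M′. Extend S to a basis by an element a of N, and discard the node containing a, if there is one.

In ⟨S_i⟩ ∩ ⟨S′_i⟩, choose a complement O_i to its intersection with ∂Z_i. Factor out all the O_i, together with the elements of S outside the nodes. The images V_i and V′_i of ⟨S_i⟩ and ⟨S′_i⟩ have equal dimension, at most 2h. The ambient space is ⟨a⟩ ⊕ V₁ ⊕ V₂ ⊕ ….

Choose bases. By Ramsey's theorem, we can keep m = 3p·|GL_d(𝔽)| indices, and factor out the other V_i, so that:

- every V_i has the same dimension d;
- the V_j-coordinates of the basis of V′_i form a matrix P, D or Q, according as j < i, j = i or j > i;
- the a-coordinates of that basis form the same row α for every i;
- e has the same coordinate vector β in every V_j.

Take j < i < l. Let T consist of a, the set S′_l, and all of S except S_i and S_j. By equivalence, r(T ∪ S_i) = r(T ∪ S′_i).

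Adding O_j raises both ranks equally, since O_j meets ⟨E−Z_j⟩ trivially. Computing in V_j ⊕ V_i, we obtain

$$d+\operatorname{rank}P=\operatorname{rank}\begin{pmatrix}P&P\\ D&P\end{pmatrix}=\operatorname{rank}P+\operatorname{rank}(D-P).$$

So D−P is invertible. By symmetry, so is D−Q.

Make all m replacements. The new near-basis together with a is again a basis. Let y_i be the coordinate vector of e in V′_i. Comparing the coordinates in V_i and V_{i+1} gives

(D−Q)y_i = (D−P)y_{i+1}.

Thus y_{i+1} = g y_i for a fixed invertible matrix g. By the choice of m, Σ y_i = 0. Hence α Σ y_i = 0, and the coefficient of a in e is unchanged. In both bases, e is spanned by the near-basis exactly when this coefficient is zero. This proves the claim.

**A nearly standard wrong set.** Call a node *dirty* for S if its piece is not standard. Ancestors of dirty nodes are dirty.

Choose a wrong near-basis S with as few dirty nodes as possible. It cannot have ℓ disjoint dirty nodes, because the claim would let us standardise some of them while keeping S wrong.

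So the dirty nodes lie on fewer than ℓ paths from the root. There are n^{O(1)} choices for these paths. There are σ^{O(ℓ log n)} = n^{O(1)} choices of standard pieces at the maximal nodes that are not dirty. These choices determine S except at fewer than ℓ dirty leaves.

**Dirty leaves.** Fix a leaf Z, one of its at most F restricted representations, and one equivalence class of pieces. For each piece T in this class, choose a matrix Φ_T with h rows whose kernel in ⟨Z⟩ is ⟨T⟩.

Associate with T the vector of all monomials of degree at most (q−1)h² in the entries of Φ_T. Select pieces whose vectors form a basis for the span of all these vectors. Only n^{O(1)} pieces are selected. Any polynomial of this degree that vanishes on the selected pieces vanishes on the whole class.

Now take a representation of M′ with this restriction to Z. Let the columns of G be a basis of ∂Z. For a given piece T, consider the polynomial

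$$\prod_{i,j}\Bigl(1-(\Phi G-\Phi_T G)_{ij}^{\,q-1}\Bigr).$$

It has degree at most (q−1)h² in Φ, and it is nonzero at Φ_T. So some selected piece T′ satisfies Φ_{T′}G = Φ_T G.

The pieces T and T′ have the same size and the same trace on ∂Z in M′, and they are equivalent in M. Exchanging them therefore keeps a near-basis wrong.

We may thus use a selected piece at every dirty leaf. The resulting list of near-bases has size n^{O(1)} and does not depend on M′. ∎

*Proof of Theorem 2.* We use induction on n. Dualising a test set costs one extra set, and so does transferring a test set from a minor.

Suppose that M is not 3-connected. Then it is a direct sum or a 2-sum of two smaller minors. Take test sets for these minors, together with the three sets that determine the order of the separation.

Now suppose that M is 3-connected, with n ≥ 4. By Tutte's Wheels and Whirls Theorem and duality, we may assume that either M∖e is 3-connected for some e, or M is a wheel or a whirl.

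If M∖e is not representable, its test set suffices. Otherwise M∖e has a (k,F)-decomposition. This follows from Theorem 3 in the first case, and from a fan ordering with singleton leaves in the second. Add the family from Proposition 6.1 to a test set for M∖e.

The recursion has O(n) steps, and each contributes polynomially many sets. ∎

*Proof of Theorem 1.* We use the halving strategy from exact learning [16]. Keep the set of all representable matroids on E that are consistent with the answers so far. Initially there are at most q^{n²} of them.

For each S ⊆ E, let f(S) be a most common rank of S among the candidates. If f is the rank function of a matroid, query a smallest test set for that matroid. Otherwise, query at most four sets on which f violates a rank axiom.

If every answer agrees with f, then f is the rank function of the input, and we output a representation of it. If some answer differs from f, then at least half of the candidates are eliminated. So there are at most n² log₂ q + 1 rounds, each with polynomially many queries. ∎
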